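\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{question}{Question}

\newcommand{\Nat}{\mathbb{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\CC}{\mathsf{AC}_\omega}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\CMC}{\mathsf{CMC}}
\newcommand{\DMC}{\mathsf{DMC}}
\newcommand{\UBP}{\mathsf{UBP}}
\newcommand{\LC}{\mathsf{LC}}
\newcommand{\HS}{\mathsf{HS}}

\begin{document}

\title{The Uniform Boundedness Principle\\ does not imply countable choice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
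\noindent
To every filter $\D$ of subgroup sequences of the groups $\mathbb{F}_2^m$ we attach a model of $\ZF$ in which some sequence of pairs has no choice function. If $\D$ is a P-filter, the model satisfies dependent multiple choice. If $\D$ is moreover rapid and contains all sequences of hyperplanes, the model also satisfies the uniform boundedness principle, the open mapping theorem and the closed graph theorem. We show in addition that these three theorems are equivalent in $\ZF$, and that their strength lies strictly between countable multiple choice and countable choice. In particular, in $\ZF$ without atoms, countable multiple choice does not imply countable choice, and dependent multiple choice does not imply dependent choice.
\end{abstract}

\section{Introduction}

This paper belongs to the study of how much choice the basic theorems of analysis require (\cite{howardrubin}, \cite{herrlich}, \cite{fellhauer}, \cite{bfk}). The textbook proof of the uniform boundedness principle ($\UBP$) uses the Baire category theorem for complete metric spaces, which is equivalent to dependent choice ($\DC$) by \cite{blair}. Sokal's proof \cite{sokal} avoids that theorem, and Fellhauer \cite{fellhauer} turned it into a proof from countable choice ($\CC$). In the other direction, Fellhauer derived from $\UBP$ the axiom of countable multiple choice ($\CMC$), as well as partial choice principles for finite sets. Thus
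$$\CC\ \Rightarrow\ \UBP\ \Rightarrow\ \CMC .$$
The exact position of $\UBP$ was left undetermined, and so was the question whether it implies $\CC$.
\smallskip

\noindent
An older problem stands in the way of a negative answer. In set theory with atoms, the second Fraenkel model satisfies the full axiom of multiple choice and contains a sequence of pairs without a choice function. This model cannot be transferred to $\ZF$, where multiple choice implies the axiom of choice \cite[Chapter 9]{jech}. To our knowledge it has remained open whether $\CMC$ implies $\CC$ in $\ZF$, and whether Blass's axiom of dependent multiple choice ($\DMC$, \cite{blass}) implies $\DC$ in $\ZF$. These are Forms 126, 8, 106 and 43 of \cite{howardrubin}; see also \cite{herrlich} and \cite{fossy}. A model of $\ZF+\UBP+\neg\CC$ necessarily settles the first of these questions. Ours settles both.
\smallskip

\noindent
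The guiding idea comes from De Bondt and Vernaeve \cite{dbv}. They proved that uniform boundedness along a filter on $\Nat$ holds for all Fr\'echet spaces exactly when the filter is a rapid$^+$ P$^+$-filter. Their sufficiency proof makes two moves: the P-property handles countably many sets of witnesses at once, and rapidity thins the result until it is dominated by a prescribed exponential growth. We make the same two moves with the filter of subgroups that defines a symmetric extension. The P-property makes countably many witnesses have finite orbits. Rapidity makes the orbit of a witness of size $4^n$ have at most $2^n$ elements, so that one of its Fourier coefficients is still large. No theorem of \cite{dbv} is used.

Two further ingredients have precedents. A $\sigma$-closed forcing with a $\sigma$-complete filter of subgroups preserves $\DC$ (see \cite{karagila}), and our proof of $\DMC$ is that argument carried out modulo finite index. Building sets of sets of generic objects through unboundedly many levels goes back to Monro \cite{monro}.

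\subsection{Terminology and notation}

We write $\Nat=\{0,1,2,\dots\}$. ``Almost all'' means all but finitely many, and a pair is a set with exactly two elements. The choice principles we need are the following.
\begin{itemize}
\item $\CC$: every sequence of non-empty sets has a choice function.
\item $\CMC$: for every sequence $(X_n)_n$ of non-empty sets there is a sequence of non-empty finite sets $F_n\subseteq X_n$.
\item $\DMC$: if $R$ is a relation on $X\neq\emptyset$ and every point has an $R$-successor, then there is a sequence of non-empty finite sets $F_n\subseteq X$ such that every point of $F_n$ has an $R$-successor in $F_{n+1}$.
\end{itemize}
$\DC$ is the last statement with singletons $F_n$. It is standard that $\DC\Rightarrow\CC$, that $\DMC\Rightarrow\CMC$, and that $\DMC+\CC\Rightarrow\DC$.

Vector spaces are real. A \textbf{Fr\'echet space} is a vector space with an increasing separating sequence of seminorms, in which every Cauchy sequence converges. A \textbf{Banach space} is a normed space in which every Cauchy sequence converges. Without choice there are more demanding notions of completeness \cite{bfk}, so these definitions give the theorems below their strongest form. By $\UBP$ we mean that every pointwise bounded family of bounded operators between two Banach spaces is bounded in norm. The open mapping and closed graph theorems are also meant for Banach spaces.

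The following principle will turn out to be the exact content of all three.

\begin{definition}
\textbf{Linear choice} $(\LC)$ is the following statement. Let $p,q_0,q_1,\dots$ be seminorms on a vector space $E$, and suppose that $p$ is unbounded on $\{q_n\le 1\}$ for every $n$. Then there is a sequence $(v_n)_n$ in $E$ with $q_n(v_n)\le 1$ for all $n$ and $\sup_n p(v_n)=\infty$.
\end{definition}

\noindent
Clearly $\CC$ implies $\LC$. As a first illustration we record some consequences that are needed later.

\begin{lemma}[$\ZF$]\label{basic}\leavevmode
\begin{enumerate}
\item[(a)] $\LC$ implies $\CMC$.
\item[(b)] Under $\CMC$, every sequence of non-empty convex subsets of vector spaces has a choice function, and so does every sequence of non-empty subsets of a linearly ordered set.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Given non-empty sets $X_n$, put $Y_n=X_0\times\dots\times X_n$ and let $Y$ be the disjoint union of the $Y_n$. It suffices to select non-empty finite subsets of infinitely many $Y_n$. Indeed, to obtain a subset of $X_k$ we project the first selected set whose index is at least $k$.

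Let $E$ consist of the finitely supported real functions on $Y$. Let every $q_n$ be the $\ell_1$-norm, and put $p(v)=\sum_n n\|v|_{Y_n}\|_1$. If $(v_k)_k$ is given by $\LC$, then the union of the supports of the $v_k$ meets infinitely many $Y_n$. For each such $n$, select the first non-empty set of the form $Y_n\cap\operatorname{supp}v_k$.

(b) Take the arithmetic means, respectively the minima, of the finite sets provided by $\CMC$.
\end{proof}

\subsection{Aims}
The paper answers the following questions, all understood over $\ZF$.
\begin{enumerate}
\item Does $\UBP$ imply $\CC$, or at least countable choice for pairs? (No: Theorem~\ref{main}.)
\item Does $\CMC$ imply $\CC$? Does $\DMC$ imply $\DC$? (No: Corollary~\ref{strict}.)
\item Does $\DMC$ imply $\UBP$? (No: Theorem~\ref{second}.)
\item Do $\UBP$, the open mapping theorem and the closed graph theorem have the same strength? (Yes: Theorem~\ref{equiv}.)
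\end{enumerate}

\section{Combinatorics of filters of subgroups}

In this section we work in $\ZFC+\CH$. The letter $m$ always ranges over the positive integers. Let $\Gamma_m$ be the additive group $\mathbb{F}_2^m$. A \textbf{subgroup sequence} is a sequence $\Delta=(\Delta_m)_m$ of subgroups $\Delta_m\le\Gamma_m$. Inclusions and intersections of such sequences are taken termwise, and $\Delta\subseteq^*\Delta'$ means that $\Delta_m\subseteq\Delta'_m$ for almost all $m$.

A \textbf{filter} is a non-empty set $\D$ of subgroup sequences that is closed under intersections, is $\subseteq^*$-upwards closed, and does not contain the zero sequence. In particular, changing finitely many terms of a member of $\D$ gives a member of $\D$.

\begin{definition}
A filter $\D$ is
\begin{itemize}
\item a \textbf{P-filter} if every countable subset of $\D$ has a $\subseteq^*$-lower bound in $\D$;
\item \textbf{rapid} if for all integers $M_0<M_1<\dots$ there is $\Delta\in\D$ with $\sum_{m\le M_n}\dim\Delta_m\le n$ for every $n$;
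\item \textbf{linear} if $(\ker\chi_m)_m\in\D$ for every sequence of characters $\chi_m:\Gamma_m\to\{-1,1\}$.
\end{itemize}
\end{definition}

\noindent
The first two notions are the usual ones for filters on $\Nat$, with dimension taking the place of cardinality.

\begin{example}\label{frechet}
The sequences $\Delta$ with $\Delta_m=\Gamma_m$ for almost all $m$ form a P-filter $\mathcal{C}$, the analogue of the Fr\'echet filter. It is neither rapid nor linear.
\end{example}

\begin{lemma}\label{exists}
There is a rapid linear P-filter.
\end{lemma}

\begin{proof}
Call $\Delta$ \emph{large} if $\limsup_m\dim\Delta_m=\infty$. The sequence $(\Gamma_m)_m$ is large, and we make three observations.

First, a $\subseteq^*$-decreasing sequence $(\Delta^k)_k$ of large sequences has a large $\subseteq^*$-lower bound. Choose $m_0<m_1<\dots$ such that $\Delta^k_{m_k}$ has dimension at least $k$ and is contained in $\Delta^i_{m_k}$ for all $i\le k$. Put $\Delta_{m_k}=\Delta^k_{m_k}$, and let all other terms be $0$.

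Second, let $\Delta$ be large and $M_0<M_1<\dots$. Choose $m_1<m_2<\dots$ with $m_k>M_{k^2}$ and $\dim\Delta_{m_k}\ge k$. Replace $\Delta_{m_k}$ by a $k$-dimensional subgroup, and all other terms by $0$. The resulting $\Delta'\subseteq\Delta$ is large, and $\sum_{m\le M_n}\dim\Delta'_m\le\sum_{k^2<n}k\le n$.

Third, if $\Delta$ is large, then so is $(\Delta_m\cap\ker\chi_m)_m$, because each dimension drops by at most one.

By $\CH$ we can list all increasing sequences of integers and all sequences of characters in order type $\omega_1$. Construct a $\subseteq^*$-decreasing sequence $(\Delta^\xi)_{\xi<\omega_1}$ of large sequences. At stage $\xi$, take a large lower bound of the earlier terms, and shrink it by the second or third observation according to the $\xi$-th item of the list. Then $\{\Delta:(\exists\xi)\ \Delta^\xi\subseteq^*\Delta\}$ is a rapid linear P-filter.
\end{proof}

\noindent
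The group $\Gamma_m$ acts on $T_m=\{0,\dots,m-1\}\times\mathbb{F}_2$ by $t\cdot(i,e)=(i,e+t_i)$. The points of $T_m$ will index $m$ pairs in our model. To realise them as pure sets, we place $m$ further levels below them.

An \textbf{$m$-graph} is a graph whose vertices are divided into levels $0,\dots,m$, such that level $m$ is $T_m$ and edges only join consecutive levels. Subgraphs are induced and always contain $T_m$. Embeddings preserve levels, edges and non-edges.

\begin{lemma}\label{rich}
There is an $m$-graph $U_m$ of cardinality $\aleph_1$ with the following properties.
\begin{enumerate}
\item[(a)] If $S$ is a countable subgraph of $U_m$ and also a subgraph of a countable $m$-graph $S'$, then $S'$ embeds in $U_m$ by a map that is the identity on $S$.
\item[(b)] Every isomorphism between countable subgraphs of $U_m$ extends to an automorphism of $U_m$.
\item[(c)] Distinct vertices on a level $j+1$ have different sets of neighbours on level $j$.
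\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_m$ be the union of a continuous $\omega_1$-chain that starts with $T_m$. At each successor step, for every $j<m$ and every countable set $A$ of existing vertices on the levels adjacent to $j$, add a new vertex on level $j$ and join it to the vertices of $A$ only. By $\CH$ the union has size $\aleph_1$.

Consequently, if $S\subseteq U_m$ is countable, $j<m$, and $A\subseteq S$ lies on the levels adjacent to $j$, then some vertex of level $j$ outside $S$ has exactly $A$ as its set of neighbours in $S$. This gives (c) at once. It gives (a) by adding one vertex at a time, and (b) by a back-and-forth argument of length $\omega_1$.
\end{proof}

\begin{definition}
A \textbf{frame} in $U_m$ is a countable subgraph $S$ together with an action of $\Gamma_m$ on $S$ by automorphisms that extends the action on $T_m$. Its \textbf{height} is the lowest level on which some vertex is moved. A frame $S'$ \textbf{extends} a frame $S$ if $S\subseteq S'$ and the two actions agree on $S$.
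\end{definition}

\noindent
Thus $T_m$ is a frame of height $m$. The next lemma says that absorbing an arbitrary countable set costs only one level.

\begin{lemma}\label{absorb}
Let $S$ be a frame of height $h$ in $U_m$, and let $R\subseteq U_m$ be countable. Then $S$ extends to a frame that contains $R$ and has height at least $h-1$.
\end{lemma}

\begin{proof}
Let $R_0$ be the set of vertices of $R\setminus S$ on levels below $h-1$, and let $R_1=R\setminus(S\cup R_0)$. All neighbours of vertices of $R_0$ lie on levels below $h$, and there $\Gamma_m$ acts trivially on $S$. Letting $\Gamma_m$ fix $R_0$ pointwise therefore gives an action by automorphisms on $S_0=S\cup R_0$.

Form the $m$-graph $S'=S_0\sqcup(\Gamma_m\times R_1)$, where $(t,u)$ has the level of $u$. Keep the edges of $S_0$ and add the following ones:
\begin{itemize}
\item join $s\in S_0$ to $(t,u)$ if $t\cdot s$ is joined to $u$ in $U_m$;
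\item join $(t,u)$ to $(t',u')$ if $t=t'$ and $u$ is joined to $u'$ in $U_m$.
\end{itemize}
The rule $t'\cdot(t,u)=(t+t',u)$ extends the action on $S_0$ to an action on $S'$ by automorphisms, which is trivial on the levels below $h-1$. Identifying $(0,u)$ with $u$ makes $S\cup R$ a subgraph of $S'$. By Lemma~\ref{rich}(a), $S'$ embeds in $U_m$ over $S\cup R$, and its image is the desired frame.
\end{proof}

\begin{lemma}\label{tower}
There are frames $S^\alpha_m$ in $U_m$, for $\alpha<\omega_1$ and $m\ge1$, such that:
\begin{enumerate}
\item[(F1)] for every $m$, the sets $S^\alpha_m$ increase with $\alpha$ and their union is $U_m$;
\item[(F2)] if $\beta\le\alpha$, then $S^\alpha_m$ extends $S^\beta_m$ as a frame for almost all $m$;
\item[(F3)] for every $\alpha$, the height of $S^\alpha_m$ tends to infinity with $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enumerate $U_m=\{u^m_\xi:\xi<\omega_1\}$ and put $S^0_m=T_m$. For $\alpha>0$, choose $\alpha_0\le\alpha_1\le\dots$ cofinal in $\alpha$; this sequence is eventually constant if $\alpha$ is a successor. By (F2) and (F3) below $\alpha$, there are $m_0<m_1<\dots$ such that, for all $m\ge m_k$, the frame $S^{\alpha_k}_m$ has height greater than $k$ and extends $S^{\alpha_i}_m$ for every $i\le k$. Put
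$$R_m=\{u^m_\xi:\xi\le\alpha\}\cup\bigcup_{\beta<\alpha}S^\beta_m .$$
For $m_k\le m<m_{k+1}$, use Lemma~\ref{absorb} to extend $S^{\alpha_k}_m$ to a frame $S^\alpha_m\supseteq R_m$ of height at least $k$. For $m<m_0$, let $S^\alpha_m$ be any frame containing $R_m$.

Properties (F1) and (F3) are clear. If $\beta<\alpha$, choose $i$ with $\beta\le\alpha_i$. For almost all $m$, the frame $S^\alpha_m$ extends $S^{\alpha_i}_m$, which in turn extends $S^\beta_m$. This is (F2).
\end{proof}

\section{Sufficient conditions for uniform boundedness}

We will construct, for each filter $\D$ in a ground model of $\ZFC+\CH$, a symmetric extension $N_\D$ with the following properties.

\begin{theorem}\label{model}\leavevmode
\begin{enumerate}
\item[(a)] In $N_\D$ there is a sequence of pairs without a choice function.
\item[(b)] If $\D$ is a P-filter, then $N_\D$ satisfies $\DMC$.
\item[(c)] If $\D$ is a rapid linear P-filter, then $N_\D$ satisfies $\LC$.
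\end{enumerate}
\end{theorem}

\noindent
After proving this, we show that $\LC$ suffices for uniform boundedness.

\subsection{The model}

Fix the graphs and frames of the previous section, and regard the $U_m$ as disjoint. Let $G_m$ be the group of those automorphisms of $U_m$ that act on $T_m$ as an element of $\Gamma_m$. Let $\tau_m:G_m\to\Gamma_m$ be the resulting homomorphism. Put
$$G=\bigoplus_m G_m ,$$
so that $g\in G$ has $g_m=\mathrm{id}$ for almost all $m$. We abbreviate $\tau_m(g_m)$ to $\tau_m(g)$.

For $\alpha<\omega_1$ and a subgroup sequence $\Delta$, let $K(\alpha,\Delta)$ be the subgroup of all $g\in G$ such that, for every $m$,
$$\tau_m(g)\in\Delta_m\qquad\text{and}\qquad g_m(s)=\tau_m(g)\cdot s\quad\text{for all }s\in S^\alpha_m ,$$
where the dot denotes the action of the frame $S^\alpha_m$. We will use three facts about these groups.
\begin{enumerate}
\item[(K1)] If $\Delta_m=0$, then $K(\alpha,\Delta)$ fixes $S^\alpha_m$ pointwise.
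\item[(K2)] The map $g\mapsto(\tau_m(g))_m$ sends $K(\alpha,\Delta)$ onto $\bigoplus_m\Delta_m$.
\item[(K3)] Let $\beta\le\alpha$ and $\Delta\subseteq\Delta'$. If $\Delta_m=0$ for each of the finitely many $m$ such that $S^\alpha_m$ does not extend $S^\beta_m$, then $K(\alpha,\Delta)\subseteq K(\beta,\Delta')$.
\end{enumerate}
Fact (K1) is immediate, (K2) follows from Lemma~\ref{rich}(b), and (K3) follows from (K1), (F1) and (F2).

Let $B$ be the set of all vertices on level $0$ of the graphs $U_m$. Let $\mathbb{P}$ be the forcing of countable partial functions from $B\times\omega_1$ to $\{0,1\}$, ordered by reverse inclusion. It is $\sigma$-closed, and $G$ acts on it through its action on $B$.

\begin{lemma}\label{normal}
The groups $K(\alpha,\Delta)$, with $\alpha<\omega_1$ and $\Delta\in\D$, form a base of a normal filter $\mathfrak{F}$ of subgroups of $G$. The stabiliser of every vertex and of every condition belongs to $\mathfrak{F}$.
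\end{lemma}

\begin{proof}
By (K3), these groups form a filter base.

For normality, let $g\in G$ and let $J$ be the finite set of $m$ with $g_m\ne\mathrm{id}$. Given $K(\beta,\Delta')$, choose $\alpha\ge\beta$ with $g_m[S^\beta_m]\subseteq S^\alpha_m$ for all $m\in J$. Choose $\Delta\in\D$ that vanishes on $J$ and satisfies $K(\alpha,\Delta)\subseteq K(\beta,\Delta')$. If $k\in K(\alpha,\Delta)$, then the $m$-th component of $g^{-1}kg$ fixes $S^\beta_m$ pointwise for $m\in J$, and equals $k_m$ for $m\notin J$. Hence $K(\alpha,\Delta)\subseteq gK(\beta,\Delta')g^{-1}$.

The claim about vertices follows from (F1) and (K1). A condition mentions only countably many vertices, all on level $0$, and these lie in $\bigcup_m S^\alpha_m$ for some $\alpha$. By (F3), only finitely many of the frames $S^\alpha_m$ have height $0$. If $\Delta\in\D$ vanishes at those $m$, then $K(\alpha,\Delta)$ fixes all the vertices in question.
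\end{proof}

\noindent
Let $\HS$ be the class of hereditarily symmetric names for $(\mathbb{P},G,\mathfrak{F})$, and let $N_\D$ be the class of their interpretations under a generic filter. We use the standard theory of symmetric extensions \cite[Chapter 5]{jech}. The class $N_\D$ is a transitive model of $\ZF$ containing the ground model. The forcing relation $\Vdash$, with quantifiers restricted to $\HS$, describes truth in $N_\D$. It satisfies the symmetry lemma: if $r\Vdash\varphi(\dot x)$ and $g\in G$, then $gr\Vdash\varphi(g\dot x)$.

For a set $X$ of names, $X^\bullet$ is the canonical name for the set of their values, and we use the same notation for indexed families. These operations commute with the action of $G$. In particular, $X^\bullet\in\HS$ whenever $X\subseteq\HS$ is invariant under a member of $\mathfrak{F}$.

For $b\in B$, let $\dot c_b$ be the canonical name for the $b$-th generic subset of $\omega_1$. For a vertex $u$ on level $j+1$, put
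$$\dot c_u=\{\dot c_v: v\text{ is a neighbour of $u$ on level }j\}^\bullet .$$
Then $g\dot c_u=\dot c_{gu}$, so all these names are in $\HS$ by Lemma~\ref{normal}. The generic subsets of $\omega_1$ are pairwise distinct. By Lemma~\ref{rich}(c) and induction on the level, distinct vertices on the same level of $U_m$ therefore give distinct sets.

Write $\dot c_{m,i,e}$ for the name attached to $(i,e)\in T_m$, and put
$$\dot P_{m,i}=\{\dot c_{m,i,0},\dot c_{m,i,1}\}^\bullet\qquad(i<m).$$
Each of these names is fixed by $G$. So $(P_{m,i})_{i<m,\,m\ge1}$ is a family of pairs in $N_\D$, indexed by a countable set of the ground model.

\begin{proof}[Proof of Theorem~\ref{model}(a)]
Suppose that $r$ forces $\dot f\in\HS$ to be a choice function for this family. Since $\mathbb{P}$ is $\sigma$-closed, we can strengthen $r$ so that $r\Vdash\dot f(m,i)=\dot c_{m,i,e(m,i)}$ for all $i<m$, where $e$ is a function in the ground model.

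Choose $K(\alpha,\Delta)\in\mathfrak{F}$, with $\Delta\in\D$, that fixes both $r$ and $\dot f$. As $\Delta$ is not the zero sequence, there are $m$, $t\in\Delta_m$ and $i<m$ with $t_i=1$. By (K2), some $g\in K(\alpha,\Delta)$ has $\tau_m(g)=t$. The symmetry lemma now gives $r\Vdash\dot f(m,i)=\dot c_{m,i,e(m,i)+1}$, which is a contradiction.
\end{proof}

\subsection{The P-property and rapidity}

Both combinatorial properties enter through the following lemma.

\begin{lemma}\label{orbits}
Let $\D$ be a P-filter, let $r\in\mathbb{P}$, and let $\dot z,\dot x_0,\dot x_1,\ldots\in\HS$. There are $\alpha<\omega_1$, $\Delta\in\D$ and integers $1\le M_0<M_1<\dots$ such that:
\begin{enumerate}
\item[(i)] $K(\alpha,\Delta)$ fixes $r$ and $\dot z$;
\item[(ii)] for $g\in K(\alpha,\Delta)$, the name $g\dot x_n$ depends only on the element $(\tau_m(g))_{m\le M_n}$ of the finite group $Q_n=\bigoplus_{m\le M_n}\Delta_m$.
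\end{enumerate}
If $\D$ is also rapid, we can arrange that $|Q_n|\le 2^n$ for every $n$.
\end{lemma}

\begin{proof}
Choose basic groups $K(\beta_n,\Delta^n)$ fixing $\dot x_n$, and $K(\beta,\Delta')$ fixing $r$ and $\dot z$. Take $\alpha<\omega_1$ above $\beta$ and all $\beta_n$. By the P-property there is $\Delta\in\D$ with $\Delta\subseteq\Delta'$ and $\Delta\subseteq^*\Delta^n$ for every $n$. After replacing finitely many terms of $\Delta$ by $0$, we obtain (i) from (K3).

Choose $1\le M_0<M_1<\dots$ such that, for all $m>M_n$, we have $\Delta_m\subseteq\Delta^n_m$ and $S^\alpha_m$ extends $S^{\beta_n}_m$. Suppose that $g,g'\in K(\alpha,\Delta)$ satisfy $\tau_m(g)=\tau_m(g')$ for all $m\le M_n$. Apply (K3) to the sequence obtained from $\Delta$ by setting its first $M_n$ terms to $0$. This shows that $g^{-1}g'\in K(\beta_n,\Delta^n)$, so $g\dot x_n=g'\dot x_n$. Thus (ii) holds.

Finally, (i) and (ii) persist when $\Delta$ is shrunk. If $\D$ is rapid, intersect $\Delta$ with a witness to rapidity for $(M_n)_n$.
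\end{proof}

\begin{proof}[Proof of Theorem~\ref{model}(b)]
Let $\dot z\in\HS$ be a name for a structure $(X,R)$, and let $r_0$ force that it satisfies the hypothesis of $\DMC$. Recursively choose names $\dot x_n\in\HS$ and a decreasing sequence of conditions below $r_0$ which force, in turn, that $\dot x_0\in X$ and that $\dot x_{n+1}$ is an $R$-successor of $\dot x_n$. Let $r$ be a lower bound of these conditions, and let $K=K(\alpha,\Delta)$ be given by Lemma~\ref{orbits}.

Each orbit $\{g\dot x_n:g\in K\}$ is finite. The name
$$\dot F=\big\langle\{g\dot x_n:g\in K\}^\bullet:n\in\Nat\big\rangle^\bullet$$
is fixed by $K$, so it belongs to $\HS$. For $g\in K$, the symmetry lemma shows that $r$ forces $g\dot x_n$ to be a point of $X$ with $R$-successor $g\dot x_{n+1}$. Hence $r$ forces that $\dot F$ witnesses $\DMC$. Since $r_0$ was arbitrary, such conditions are dense below every condition forcing the hypothesis.
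\end{proof}

\begin{proof}[Proof of Theorem~\ref{model}(c)]
Let $\dot z\in\HS$ name a vector space $E$ together with its operations and seminorms $p,(q_n)_n$, and let $r_0$ force the hypothesis of $\LC$. By $\sigma$-closure there are $r\le r_0$ and names $\dot x_n\in\HS$ such that, for every $n$,
$$r\Vdash\ \dot x_n\in E,\quad q_n(\dot x_n)\le1,\quad p(\dot x_n)\ge4^n .$$
Apply Lemma~\ref{orbits}, with $|Q_n|\le2^n$. For $t\in Q_n$, put $\dot x_n^t=g\dot x_n$, where $g\in K(\alpha,\Delta)$ is any element with $(\tau_m(g))_{m\le M_n}=t$. Such a $g$ exists by (K2), and $\dot x_n^0=\dot x_n$. By the symmetry lemma, $r$ forces that $\dot x^t_n\in E$ and $q_n(\dot x_n^t)\le1$.

\smallskip\noindent
\emph{Step 1: a large Fourier coefficient.} In any extension by a generic filter containing $r$, define for each character $\chi:Q_n\to\{-1,1\}$ the vector
$$y_{n,\chi}=\frac1{|Q_n|}\sum_{t\in Q_n}\chi(t)\,x_n^t .$$
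Then $q_n(y_{n,\chi})\le1$, and $\sum_\chi y_{n,\chi}=x_n$ by orthogonality of characters. There are at most $2^n$ characters, so $p(y_{n,\chi})\ge2^n$ for at least one of them. Using $\sigma$-closure again, we find $r'\le r$ and a sequence $(\chi_n)_n$ in the ground model such that $r'\Vdash p(y_{n,\chi_n})\ge2^n$ for all $n$.

\smallskip\noindent
\emph{Step 2: two constraints for each $m$.} Characters of $\Delta_m$ extend to $\Gamma_m$. We can therefore write $\chi_n(t)=\prod_{m\le M_n}\chi_{n,m}(t_m)$, where $\chi_{n,m}$ is a character of $\Gamma_m$. For $m>M_n$, let $\chi_{n,m}$ be trivial.

Each $\Gamma_m$ has finitely many characters. By compactness, there are characters $\lambda_m$ of $\Gamma_m$ and indices $n_0<n_1<\dots$ such that
$$\chi_{n_k,m}=\lambda_m\qquad\text{whenever }k\ge1\text{ and }m\le M_{n_{k-1}} .$$
For each $m$, put $\mu_m=\chi_{n_k,m}$, where $k$ is least with $m\le M_{n_k}$. For all $k$ and $m$, the character $\chi_{n_k,m}$ is then equal to $\lambda_m$, equal to $\mu_m$, or trivial. Since $\D$ is linear, the sequence
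$$\Delta'=(\Delta_m\cap\ker\lambda_m\cap\ker\mu_m)_m$$
belongs to $\D$. Put $K'=K(\alpha,\Delta')$. For all $g\in K'$ and all $k$, we have
\begin{equation}\label{kill}
\chi_{n_k}\big((\tau_m(g))_{m\le M_{n_k}}\big)=1 .
\end{equation}

\smallskip\noindent
\emph{Step 3: the sequence lies in the model.} Let $\dot w_k=\langle\dot x^t_{n_k}:t\in Q_{n_k}\rangle^\bullet$. This names a finite tuple and belongs to $\HS$. The name
$$\dot W=\big\langle\{g\dot w_k:g\in K'\}^\bullet:k\in\Nat\big\rangle^\bullet$$
is fixed by $K'$, so it belongs to $\HS$ as well. For $g\in K'$ we have
$$g\dot w_k=\langle\dot x^{t+s}_{n_k}:t\in Q_{n_k}\rangle^\bullet,\qquad s=(\tau_m(g))_{m\le M_{n_k}},$$
and $\chi_{n_k}(s)=1$ by (\ref{kill}). Hence, if the generic filter contains $r'$, all tuples $w$ in the non-empty set $W_k$ give the same vector
$$\frac1{|Q_{n_k}|}\sum_{t\in Q_{n_k}}\chi_{n_k}(t)\,w(t)=y_{n_k,\chi_{n_k}} .$$
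Call this vector $v_{n_k}$, and put $v_n=0$ for all other $n$. The sequence $(v_n)_n$ is definable from $W$, $z$ and parameters in the ground model, so it belongs to $N_\D$. It satisfies $q_n(v_n)\le1$ and $p(v_{n_k})\ge2^{n_k}$. Thus $r'\le r_0$ forces the conclusion of $\LC$, and a density argument completes the proof.
\end{proof}

\subsection{From linear choice to Banach's theorems}

A seminorm $p$ is \textbf{countably subadditive} if $p(\sum_n x_n)\le\sum_n p(x_n)$ for every convergent series. The next statement is Zabreiko's lemma \cite{zabreiko}. Our task is only to keep track of the choices in its proof.

\begin{lemma}[$\ZF+\LC$]\label{zab}
Every countably subadditive seminorm $p$ on a Fr\'echet space $X$ is continuous.
\end{lemma}

\begin{proof}
Let $(q_n)_n$ be the increasing sequence of seminorms defining $X$. Suppose that $p$ is discontinuous, so that it is unbounded on every $0$-neighbourhood. Applying $\LC$ to $p$ and the seminorms $(n+1)q_n$, we find $v_n\to0$ with $\sup_n p(v_n)=\infty$. Let $X_0$ be the closed linear span of the $v_n$. We reach a contradiction by showing that $p$ is continuous on $X_0$.

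The space $X_0$ is a separable complete metric space. Its points are determined by their distances to the terms of a dense sequence. So $X_0$ injects into $\mathbb{R}^\Nat$ and can be linearly ordered. Put $D=\{x\in X_0:p(x)\le1\}$. By Lemma~\ref{basic}, we can pick a point of $D$ in each member of a countable base that meets $D$. This gives a dense sequence $(d_i)_i$ in $D$.

Baire's theorem for separable complete metric spaces needs no choice, since all balls can be taken from a fixed enumeration. As $X_0=\bigcup_{k\ge1}k\overline D$ and $\overline D$ is convex and symmetric, $\overline D$ is a $0$-neighbourhood in $X_0$.

Let $x_0\in\overline D$. Given $x_j\in2^{-j}\overline D$, let $i_j$ be the least index for which $x_{j+1}=x_j-2^{-j}d_{i_j}$ lies in $2^{-j-1}\overline D$ and satisfies $q_j(x_{j+1})\le2^{-j}$. Then $x_0=\sum_j2^{-j}d_{i_j}$, and hence $p(x_0)\le2$. So $p$ is bounded on a $0$-neighbourhood of $X_0$, as required.
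\end{proof}

\begin{corollary}[$\ZF+\LC$]\label{banach}
Every pointwise bounded family of continuous linear maps from a Fr\'echet space to a locally convex space is equicontinuous. Moreover, the open mapping theorem holds.
\end{corollary}

\begin{proof}
Let $\mathcal{T}$ be such a family, and let $\rho$ be a continuous seminorm on the target space. The seminorm $\sup_{T\in\mathcal{T}}\rho\circ T$ is finite and countably subadditive, hence continuous by Lemma~\ref{zab}.

Now let $T:X\to Y$ be a bounded linear surjection between Banach spaces, and put $p(y)=\inf\{\|x\|:Tx=y\}$. Suppose that $y=\sum_n y_n$ with $\sum_n p(y_n)<\infty$, and let $\varepsilon>0$. The sets
$$\{x\in X: Tx=y_n,\ \|x\|<p(y_n)+\varepsilon2^{-n}\}$$
are non-empty and convex, so Lemma~\ref{basic} selects a point $x_n$ from each. Then $T(\sum_n x_n)=y$, whence $p(y)\le\sum_n p(y_n)+2\varepsilon$. Thus $p$ is countably subadditive. By Lemma~\ref{zab} it is continuous, which means that $T$ is open.
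\end{proof}

\section{Necessary conditions for uniform boundedness}

\subsection{Uniform boundedness implies linear choice}

\begin{lemma}[$\ZF$]\label{necessary}
$\UBP$ implies $\LC$.
\end{lemma}

\begin{proof}
We first recall why $\UBP$ implies $\CMC$ (compare \cite{fellhauer}). Let $Y_n$ and $Y$ be as in the proof of Lemma~\ref{basic}(a). Let $c_0(Y)$ be the Banach space of real functions $x$ on $Y$ for which every set $\{|x|>\varepsilon\}$, $\varepsilon>0$, is finite. The operator $x\mapsto n\,x\,\mathbf{1}_{Y_n}$ has norm $n$. By $\UBP$, some $x\in c_0(Y)$ is non-zero on infinitely many $Y_n$. For each such $n$, the points where $|x|$ attains its maximum over $Y_n$ form a non-empty finite set. This yields $\CMC$.

It follows that every seminormed space $E$ has a Banach completion, namely its Cauchy sequences modulo its null sequences. Indeed, let $(z_k)_k$ be a Cauchy sequence in that space. Lemma~\ref{basic}(b) selects points of $E$ within distance $2^{-k}$ of $z_k$, and these points represent the limit.

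Now let $E,p,(q_n)_n$ satisfy the hypothesis of $\LC$. Let $Z$ be the completion of $(E,p)$, and let $E_n$ be the completion of $E$ under the seminorm $\max(q_n,\,p/(n+1))$. The identity of $E$ induces a bounded operator $J_n:E_n\to Z$. Since some $v\in E$ has $q_n(v)\le1$ and $p(v)=n+1$, we have $\|J_n\|=n+1$.

Let $X$ be the Banach space of bounded sequences $x=(x_n)_n$ with $x_n\in E_n$, under the supremum norm. The operator $x\mapsto J_nx_n$ has norm $n+1$. By $\UBP$, there is $x\in X$ with $\|x\|\le1/2$ and $\sup_n\|J_nx_n\|=\infty$. By Lemma~\ref{basic}(b), we can select $v_n\in E$ whose distance to $x_n$ in $E_n$ is less than $1/(2n+2)$. Then $q_n(v_n)\le1$ and $p(v_n)\ge\|J_nx_n\|-1/2$.
\end{proof}

\subsection{The P-property alone does not suffice}

\begin{lemma}\label{fails}
For the filter $\mathcal{C}$ of Example~\ref{frechet}, $\LC$ fails in $N_{\mathcal{C}}$.
\end{lemma}

\begin{proof}
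We first check that $\LC$ gives every sequence $(P_n)_n$ of pairs a choice function on an infinite set of indices. Let $E$ consist of the finitely supported real functions on $\bigsqcup_nP_n$ whose sum over each $P_n$ is zero. Let all $q_n$ be the $\ell_1$-norm, and put $p(v)=\sum_n n\|v|_{P_n}\|_1$. If $(v_k)_k$ is given by $\LC$, then for infinitely many $n$ some $v_k$ is non-zero on $P_n$. For such $n$, take the least such $k$ and choose the point of $P_n$ at which $v_k$ is positive.

Suppose now that $r$ forces $\dot f\in\HS$ to choose from infinitely many of the pairs $P_{m,i}$. By $\sigma$-closure, we may assume that $r$ decides the domain of $\dot f$ and all its values. Let $K(\alpha,\Delta)$, with $\Delta\in\mathcal{C}$, fix $r$ and $\dot f$. The domain of $\dot f$ involves infinitely many $m$, so it contains some $(m,i)$ with $\Delta_m=\Gamma_m$. By (K2), an element of $K(\alpha,\Delta)$ interchanges $\dot c_{m,i,0}$ and $\dot c_{m,i,1}$. The symmetry lemma gives a contradiction, as in the proof of Theorem~\ref{model}(a).
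\end{proof}

\section{Conclusions and additional remarks}

We now assemble the results of Sections 3 and 4.

\begin{theorem}[$\ZF$]\label{equiv}
The following statements are equivalent.
\begin{enumerate}
\item Linear choice.
\item The uniform boundedness principle for maps from Fr\'echet spaces to locally convex spaces.
\item The open mapping theorem.
\item The closed graph theorem.
\item $\UBP$.
\end{enumerate}
\end{theorem}

\begin{proof}
Corollary~\ref{banach} gives $1\Rightarrow2$ and $1\Rightarrow3$. The implication $2\Rightarrow5$ is trivial, and $5\Rightarrow1$ is Lemma~\ref{necessary}. For $3\Rightarrow4$, apply the open mapping theorem to the projection of a closed graph onto its domain.

For $4\Rightarrow5$, let $\mathcal{T}$ be a pointwise bounded family of bounded operators from $X$ to $Y$. The map $x\mapsto(Tx)_{T\in\mathcal{T}}$ takes values in the Banach space $\ell_\infty(\mathcal{T},Y)$. Its graph is the intersection of the closed sets $\{(x,z):z(T)=Tx\}$, so the map is bounded.
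\end{proof}

\begin{theorem}\label{main}
If $\ZF$ is consistent, then so is $\ZF$ together with all of the following:
\begin{itemize}
\item the uniform boundedness principle, the open mapping theorem and the closed graph theorem;
\item $\DMC$;
\item there is a sequence of pairs without a choice function.
\end{itemize}
\end{theorem}

\begin{proof}
The constructible universe satisfies $\ZFC+\CH$. Over it, form $N_\D$ for the filter $\D$ of Lemma~\ref{exists}, and apply Theorems~\ref{model} and~\ref{equiv}.
\end{proof}

\begin{theorem}\label{second}
If $\ZF$ is consistent, then so is $\ZF+\DMC+\neg\UBP$.
\end{theorem}

\begin{proof}
The model $N_{\mathcal{C}}$ satisfies $\DMC$ by Theorem~\ref{model}(b). It does not satisfy $\UBP$, by Lemmas~\ref{necessary} and~\ref{fails}.
\end{proof}

\begin{corollary}\label{strict}
Assume that $\ZF$ is consistent. Then neither implication in $\CC\Rightarrow\UBP\Rightarrow\CMC$ can be reversed in $\ZF$. Moreover, $\DMC$ implies neither $\DC$ nor $\CC$ in $\ZF$.
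\end{corollary}

\subsection{Baire category}

Fossy and Morillon \cite{fossy} proved that $\DMC$ is equivalent to the statement that every compact Hausdorff space is a Baire space. By Blair's theorem \cite{blair}, $\DC$ is equivalent to the same statement for complete metric spaces. Theorem~\ref{main} therefore separates the two classical forms of Baire's theorem.

\begin{corollary}
If $\ZF$ is consistent, then the Baire category theorem for compact Hausdorff spaces does not imply in $\ZF$ the one for complete metric spaces. This remains true if the statements of Theorem~\ref{equiv} are added as axioms.
\end{corollary}

\subsection{The role of the levels}

\begin{remark}
The unbounded number of levels in our construction cannot be avoided. Fix an ordinal $\kappa$ and $j\in\Nat$, and let $\mathcal{P}^j(\kappa)$ be the $j$-th iterated power set of $\kappa$. Under $\CMC$, every sequence of finite sets $A_n\subseteq\mathcal{P}^j(\kappa)$ admits a sequence of linear orders.

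For $j=0$ this is clear. For $j>0$, use $\CMC$ to select, for each $n$, finitely many finite subsets of $\mathcal{P}^{j-1}(\kappa)$ that each separate the members of $A_n$. Let $B_n$ be their union. The sets $B_n$ can be ordered by induction, and the $A_n$ are then ordered lexicographically. So each application of $\CMC$ descends one level, which is exactly the loss allowed in Lemma~\ref{absorb}.
\end{remark}

\noindent
The proof of Lemma~\ref{necessary} applies $\UBP$ to spaces that are far from Hilbertian. We do not know whether this is essential.

\begin{question}
Is the uniform boundedness principle for Hilbert spaces strictly weaker than $\UBP$ in $\ZF$?
\end{question}

\end{document}
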